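\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\dd{{\mathbf d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Syzygies of powers and of adjoint bundles]{Sharp bounds for syzygies of powers of a very ample line bundle and of adjoint bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Mathematics Subject Classification (2020): 13D02, 14N05, 14F17}

\begin{document}

\begin{abstract}
Let $L$ be a very ample line bundle which embeds a complex projective variety $X$ as an $m$-regular subvariety, $m\geq 3$. For every $\ell\geq\frac{m-1}{2}$ we find the largest $p$ such that $L^{\ell}$ must satisfy property $N_p$. It is $2\ell+1-m$ for $\ell\leq m-2$, it is $2\ell-1$ for $\ell=m-1$, and it is $3\ell-3$ for $\ell\geq m$. We then show that a bound of slope three also holds below the regularity, and that for smooth $X$ the regularity can be replaced by a numerical condition on $K_X$. In particular, if $X$ is smooth of dimension $n\leq 3$ and $B$ is nef, then $K_X\otimes L^{n+1+t}\otimes B$ satisfies $N_{3t-3}$, where the theorem of Ein and Lazarsfeld gives $N_t$. For $n\geq 4$ this holds under one more nefness assumption.
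\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be a very ample line bundle on a projective variety $X$, and put $V=H^0(X,L)$. The syzygies of $L^{\ell}$ stay linear for more and more steps as $\ell$ grows. We ask how many linear steps can be guaranteed from the cohomology of the first embedding $X\subset\P(V)$.

\begin{definition}
For a very ample line bundle $A$ on $X$, put $R(A)=\bigoplus_{j\geq0}H^0(X,A^j)$ and $S=\operatorname{Sym}H^0(X,A)$. Then $A$ has property $N_p$ if $\operatorname{Tor}^S_k(R(A),\mathbb C)_{k+q}=0$ whenever $k\leq p$ and $q\geq2$.
\end{definition}

M. Green \cite{Green2} proved that $\O_{\P^r}(\ell)$ satisfies $N_{\ell}$. This was extended to other varieties in two ways. Recall that $X\subset\P(V)$ is called $m$-regular if its ideal sheaf $\mathcal I_X$ is $m$-regular.

\begin{theorem}[E. Park, \cite{Park}]\label{thm:Park}
Let $X\subset\P(V)$ be $m$-regular. Then $L^{\ell}$ satisfies $N_0$ for $\ell\geq\frac{m-1}{2}$, $N_{\ell-1}$ for $\ell=m-1$, and $N_{\ell}$ for $\ell\geq m$.
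\end{theorem}

\begin{theorem}[L. Ein and R. Lazarsfeld, \cite{EL}]\label{thm:EL}
Let $X$ be smooth of dimension $n$, let $B$ be a nef line bundle and let $t\geq1$. Then $K_X\otimes L^{n+1+t}\otimes B$ satisfies $N_t$.
\end{theorem}

\noindent F. J. Gallego and B. P. Purnaprajna \cite{GP} gave a similar bound in terms of the regularity of $\O_X$. W. Bruns, A. Conca and T. R\"omer \cite{BCR} proved $N_{\ell+1}$ for $\O_{\P^r}(\ell)$ and carried it over to high Veronese subrings of any standard graded algebra. All these bounds have slope one.

G. Ottaviani and R. Paoletti \cite{OP} showed that $\O_{\P^r}(\ell)$ fails $N_{3\ell-2}$ for $r\geq2$ and $\ell\geq3$. They conjectured that $N_{3\ell-3}$ holds, and proved it for $r=2$. T. Vu settled the cases $\ell=3$ \cite{Vu3} and $\ell=4$ \cite{Vu4}. Park \cite[Conjecture B]{Park} conjectured $N_{3\ell-3}$ for every $m$-regular variety and all $\ell\geq m$.

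Our first theorem gives the optimal bound in the whole range covered by Theorem \ref{thm:Park}.

\begin{theorem}\label{thm:main}
Let $X\subset\P(V)$ be $m$-regular and let $\ell\geq1$.\\
$(1)$ If $\frac{m-1}{2}\leq\ell\leq m-2$, then $L^{\ell}$ satisfies $N_{2\ell+1-m}$.\\
$(2)$ If $\ell=m-1\geq2$, then $L^{\ell}$ satisfies $N_{2\ell-1}$.\\
$(3)$ If $\ell\geq m$, then $L^{\ell}$ satisfies $N_{3\ell-3}$.\\
For every $m\geq3$ and every $\ell\geq\frac{m-1}{2}$, the stated index cannot be increased.
\end{theorem}

Part $(3)$ contains the two conjectures above. However, $m$ measures the failure of $k$-normality, and it can be far larger than the regularity of $\O_X$. The next theorem shows that slope three does not require $\ell\geq m$. Its second case does not involve $m$ at all.

\begin{theorem}\label{thm:below}
Let $\ell>\rho\geq1$ be integers. Then $L^{\ell}$ satisfies $N_{3(\ell-\rho)-3}$ in each of the following cases.\\
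$(1)$ $\O_X$ is $\rho$-regular, $X\subset\P(V)$ is $m$-regular, and $2\ell\geq m+\rho$.\\
$(2)$ $X$ is smooth of dimension $n$, $L^{\rho-n-1}\otimes K_X^{-1}$ is nef, and $2\ell\geq(n-1)\rho$.
\end{theorem}

Case $(2)$ comes from the following strengthening of Theorem \ref{thm:EL}.

\begin{theorem}\label{thm:adjoint}
Let $X$ be smooth of dimension $n$ and put $D=K_X\otimes L^{n+1}$. Let $B$ be a nef line bundle, let $t\geq1$, and put $A=D\otimes L^t\otimes B$.\\
$(1)$ If $A^2\otimes D^{1-n}$ is nef, then $A$ satisfies $N_{3t-3}$. The hypothesis is automatic for $n\leq3$.\\
$(2)$ Without this hypothesis, $A$ satisfies $N_p$ for $p=\min\{2t,3t-3\}$.
\end{theorem}

\noindent {\bf Remark 1.1.} On $\P^n$ with $L=\O(1)$ and $B$ trivial we have $A=\O(t)$. So by \cite{OP}, Theorem \ref{thm:adjoint}.$(1)$ is sharp for all $n\geq2$ and $t\geq3$. We have not been able to remove its hypothesis for $n\geq4$. We also do not know the best constant term in Theorem \ref{thm:below}. \qed\\

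\noindent {\bf Example 1.1.} A general line bundle of degree $g+3$ on a smooth curve of genus $g\geq2$ is nonspecial and embeds the curve in $\P^3$. Thus $\O_X$ is $2$-regular, while $m$-regularity forces $\binom{m+2}{3}\geq g$. So $m$ is not bounded in terms of $\rho$ and the dimension. \qed\\

All three theorems rest on a vanishing theorem on projective space. For $d\geq1$ let $M_d$ be the kernel of the evaluation map $S^dV\otimes\O_{\P(V)}\to\O_{\P(V)}(d)$.

\begin{theorem}\label{thm:tensor}
On any projective space and for all $i\geq2$,\\
$(1)$ $H^i(M_d^{\otimes p}(1-i))=0$ if $p\leq2d$, and\\
$(2)$ $H^i(M_d^{\otimes p}(2-i))=0$ if $p\leq3d-1$.
\end{theorem}

Theorems \ref{thm:below} and \ref{thm:adjoint} need the full tensor powers here, and not only the exterior powers. The proof is by induction on $d$. Multiplication by a varying linear form embeds $M_{d-1}$ in $M_d$. The error terms live on the universal hyperplane, and they vanish by the Borel--Weil theorem because the Schur functors occurring in them have a long first row.

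Some of the tools have precedents. J. Park \cite{JPark} filtered $M_d$ by means of a family of hyperplanes. Testing a Schur functor in as many variables as it has rows is used in \cite{Vu4}, and Step 1 of Proposition \ref{prop:row} is related to the determinantal Koszul cycles of \cite{BCR} and \cite{Vu4}. The non-exact resolutions in \S4.3, and the use there of the Le Potier--Sommese theorem, follow \cite{EL}.\\

{\bf Organization of the paper.} \S2 collects the facts we need on regularity, Koszul cohomology and Schur functors. In \S3 we prove Theorem \ref{thm:tensor} and the bounds of Theorem \ref{thm:main}. In \S4 we prove Theorems \ref{thm:below} and \ref{thm:adjoint}, and show that Theorem \ref{thm:main} is optimal.\\

{\bf Notations.} The ground field is $\mathbb C$. We write $\P=\P(V)=\operatorname{Proj}\operatorname{Sym}V$ and $x_+=\max\{x,0\}$. Sheaves on $X$ are also regarded as sheaves on $\P$, so that $\mathcal F(1)=\mathcal F\otimes L$. The Schur functor of a partition $\mu$ is $S_{\mu}$.

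\section{Preliminaries}

\subsection{Weak regularity}
A $c$-regular sheaf on $\P$ has a resolution whose $s$-th term is a sum of copies of $\O(-c-s)$. Its tensor product with a $c'$-regular vector bundle is $(c+c')$-regular \cite[Propositions 1.8.8 and 1.8.9]{L}. The bundle $M_d$ is $1$-regular.

We call a sheaf $\mathcal F$ on $\P$ \emph{weakly $c$-regular} if $H^i(\mathcal F(c-i))=0$ for all $i\geq2$.

\begin{lemma}\label{lem:weak}
$(1)$ Let $E$ be a weakly $c$-regular vector bundle and $\mathcal F$ a $c'$-regular sheaf. Then $E\otimes\mathcal F$ is weakly $(c+c')$-regular. In particular $E$ and $E\otimes M_d$ are weakly $(c+1)$-regular.\\
$(2)$ $M_d^{\otimes k}$ is weakly $(k-d)_+$-regular.\\
$(3)$ If $M_d^{\otimes k}$ is weakly $c$-regular for all $k\leq p$, then so is $M_d^{\otimes k}\otimes M_{d+1}^{\otimes k'}$ for $k+k'\leq p$.
\end{lemma}

\begin{proof}
$(1)$ Tensor the resolution of $\mathcal F$ with $E$.

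$(2)$ Use induction on $k$ and the sequence
\[
0\to M_d^{\otimes k}\to S^dV\otimes M_d^{\otimes(k-1)}\to M_d^{\otimes(k-1)}(d)\to0,
\]
whose last term is $(k-1-d)$-regular.

$(3)$ The kernel of $S^dV\otimes V\otimes\O\to\O(d+1)$ has $M_{d+1}$ as a direct summand. It is an extension of the $0$-regular bundle $M_1(d)$ by $M_d\otimes V$. So if $E$ and $E\otimes M_d$ are weakly $c$-regular, then so is $E\otimes M_{d+1}$. Now use induction on $k'$.
\end{proof}

\subsection{Cohomological criterion of property $N_p$}

\begin{lemma}\label{lem:criterion}
Let $A$ be very ample, and let $U\to H^0(X,A)$ be a linear map whose image generates $A$. Let $M_U$ be the kernel of $U\otimes\O_X\to A$. Suppose that
\begin{equation}\label{eq:koszul}
\textstyle\bigwedge^{k+1}U\otimes H^0(A^j)\to H^0(\bigwedge^kM_U\otimes A^{j+1})
\end{equation}
is surjective for $0\leq k\leq p$ and $j\geq1$. Then $A$ satisfies $N_p$. The map \eqref{eq:koszul} is surjective if $H^1(\bigwedge^{k+1}M_U\otimes A^j)=0$.
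\end{lemma}

\begin{proof}
Put $K_{k,q}(U)=\operatorname{Tor}_k^{\operatorname{Sym}U}(R(A),\mathbb C)_{k+q}$. By the Koszul complex, the cokernel of \eqref{eq:koszul} is $K_{k,j+1}(U)$, and it embeds in the stated $H^1$. Replacing $U$ by its image replaces $K_{k,q}(U)$ by a direct summand. If $U'$ is obtained from $U$ by adding one section, then $K_{k,q}(U)\to K_{k,q}(U')\to K_{k-1,q}(U)$ is exact. So the vanishing passes to $H^0(X,A)$.
\end{proof}

\subsection{Schur functors in the first cohomology}
For a list $\dd=(d_1,\dots,d_k)$ of positive integers put $M_{\dd}=M_{d_1}\otimes\cdots\otimes M_{d_k}$. This bundle is resolved by the tensor product of the complexes $S^{d_l}V\otimes\O\to\O(d_l)$. For $b\geq0$ we may compute $H^1(\P(V),M_{\dd}(b))$ by taking global sections of this resolution. It is therefore a polynomial functor of $V$, and a subquotient of
\[
\bigoplus_l\Big(S^{b+d_l}V\otimes\bigotimes_{l'\neq l}S^{d_{l'}}V\Big).
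\]
We call $(\mu,\dd,b)$ an \emph{occurrence} if $S_{\mu}$ is a summand of this functor. This can be tested on any $V$ with $S_{\mu}V\neq0$. In an occurrence $\mu$ has at least two rows, because $H^1$ vanishes on a point. Moreover
\begin{equation}\label{eq:basic}
|\mu|=b+\sum d_l,\qquad\mu_1\geq b+\min d_l,\qquad k\geq b+2.
\end{equation}
The second relation comes from Pieri's rule, and the third from the $k$-regularity of $M_{\dd}$.

Let $\check\P$ be the space of lines in $V$, with tautological sequence $0\to\Lambda\to V\otimes\O\to Q\to0$. Put $Z=\P\times\check\P$ and let $\pi:Z\to\check\P$ be the projection. We omit pull-backs from the notation. The universal hyperplane $Y=\P(Q)\subset Z$ has $\O_Z(-Y)=\Lambda(-1)$, where twists refer to $\P$. Let $\overline M_d$ be the kernel of $S^dQ\otimes\O_Y\to\O_Y(d)$. On $Y$ we have
\begin{equation}\label{eq:restrict}
0\to\Lambda\otimes S^{d-1}V\to M_d|_Y\to\overline M_d\to0.
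\end{equation}
For $b\geq0$ each $R^c\pi_*\overline M_{\dd}(b)$ is a direct sum of bundles $S_{\mu}Q$. If $c=1$, each such $(\mu,\dd,b)$ is an occurrence.

We use two cases of the Borel--Weil--Bott theorem, for $S_{\mu}Q\neq0$. First, $H^0(S_{\mu}Q)=S_{\mu}V$ and the higher cohomology of $S_{\mu}Q$ vanishes. Second,
\begin{equation}\label{eq:BW}
\operatorname{Hom}(S_{\mu}Q\otimes\Lambda^{\nu},\O_{\check\P})=0\quad\text{if }\nu<\mu_1.
\end{equation}

\section{The main theorem}

We keep the notations of \S2.3.\\

\noindent {\bf Proof of Theorem \ref{thm:tensor}.} Put $p_2(d)=2d$ and $p_3(d)=3d-1$. We must show that $M_d^{\otimes p}$ is weakly $(e-1)$-regular for $e\in\{2,3\}$ and $p\leq p_e(d)$. We use induction on $d$, for both values of $e$ and all projective spaces at once. The case $d=1$ follows from Lemma \ref{lem:weak}.

Let $d\geq2$ and $\delta=d-1$. Since $p\leq p_e(\delta)+e$, the induction hypothesis and Lemma \ref{lem:weak}.$(1)$ show that, for $0\leq k\leq p$,
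\begin{equation}\label{eq:ind}
M_{\delta}^{\otimes(p-k)}\text{ is weakly }\big(e-1+(e-k)_+\big)\text{-regular.}
\end{equation}
Let $r=\dim\P$ and fix $i$ with $2\leq i\leq r$. Put $b=e-1-i$ and $E=M_d^{\otimes p}(b)$. For a sheaf $\mathcal F$ on $Z$ put
\[
T^q(\mathcal F)=H^{q+r}(Z,\mathcal F\otimes\omega_{\check\P}).
\]
Then $T^i(E)=H^i(\P,E)$, and we must show that this group is zero. By the Leray spectral sequence, $T^q(\mathcal F)=0$ if $R^c\pi_*\mathcal F=0$ for all $c\geq q$.\\

\underline{\textit{Step 1. Adapted frames.}} On $Z$ there is an exact sequence of vector bundles
\[
0\to\Lambda\otimes M_{\delta}\to M_d\to\mathcal R\to0,\qquad\mathcal R=\ker\big(S^dQ\otimes\O_Z\to\O_Y(d)\big).
\]
Near a point of $Y$ let $f$ be an equation of $Y$. Choose a local frame of $M_d$ consisting of elements $\alpha_1,\alpha_2,\dots$, one element $\beta$, and elements $\gamma_1,\gamma_2,\dots$, as follows. The $\alpha$'s form a frame of $\Lambda\otimes M_{\delta}$. Together with $\beta$ they restrict to a frame of the subbundle $\Lambda\otimes S^{\delta}V$ in \eqref{eq:restrict}.

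The $\gamma$'s then map to a frame of $\overline M_d$. The image of $\beta$ in $S^dQ$ vanishes on $Y$, so it has the form $f\epsilon$. As $f\epsilon$ and the $\gamma$'s form a frame of $\mathcal R$, the element $\epsilon$ and the $\gamma$'s form a frame of $S^dQ$.

Tensor monomials in the frame of $M_d$ give a local frame of $E$. We always write $g$ for the number of factors of type $\gamma$ in a monomial.\\

\underline{\textit{Step 2. Allowing poles.}} Let $E^+\supset E$ be the subsheaf of $E(eY)$ generated near $Y$ by all monomials, each multiplied by $f^{-(e-g)_+}$. It does not depend on the frame. Indeed, the $\alpha$'s and the $\beta$ of another adapted frame are combinations of the $\alpha$'s, $\beta$ and the $f\gamma$'s.

Filter $E^+/E$ by the pole order $u=1,\dots,e$. The $u$-th layer is the subbundle of $E(uY)|_Y$ spanned by the monomials with $g\leq e-u$. By \eqref{eq:restrict} it is filtered by sums of bundles $\overline M_d^{\otimes g}(b+u)$ with $g\leq e-1$, twisted by powers of $\Lambda$. For $c\geq i-1$ we have $c+b+u\geq e-1\geq g$, so $R^c\pi_*$ of these bundles vanishes by regularity. Hence $T^{i-1}(E^+/E)=0$, and $T^i(E)$ embeds in $T^i(E^+)$. It is enough to show that $T^i(E^+)=0$.\\

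\underline{\textit{Step 3. Lowering the degree.}} Filter $E^+$ by the number $k$ of factors that are not of type $\alpha$, and put $a=p-k$. The $k$-th graded piece is a sum of copies of
\[
E_k=\Lambda^a\otimes M_{\delta}^{\otimes a}(b)\otimes\mathcal R_k.
\]
Here $\mathcal R_k$ agrees with $(S^dQ)^{\otimes k}$ away from $Y$. Near $Y$ it is generated by the monomials in $\epsilon$ and the $\gamma$'s, each multiplied by
\[
f^{k-g-(e-g)_+}=f^{k-\max\{g,e\}}.
\]

If $k\leq e$, then $\mathcal R_k=(S^dQ)^{\otimes k}((e-k)Y)$. In this case $T^i(E_k)=0$, because $H^c(\P,M_{\delta}^{\otimes a}(b+e-k))=0$ for $c\geq i$ by \eqref{eq:ind}.

Let $k>e$. Then $E_k$ is contained in $E_k'=\Lambda^a\otimes M_{\delta}^{\otimes a}(b)\otimes(S^dQ)^{\otimes k}$, and $T^i(E_k')=0$ by \eqref{eq:ind}. It remains to prove that $T^{i-1}(E_k'/E_k)=0$.

Filter $(S^dQ)^{\otimes k}/\mathcal R_k$ by the powers $f^v$, $0\leq v<k-e$. The $v$-th layer is the quotient of $(S^dQ)^{\otimes k}(-vY)|_Y$ by the monomials with $g\geq k-v$. It is filtered by sums of the bundles
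\[
\Lambda^v\otimes\overline M_d^{\otimes g}\big((k-g)d-v\big),\qquad g+v\leq k-1.
\]
Now apply \eqref{eq:restrict} to the $a$ factors $M_{\delta}|_Y$. We find that $E_k'/E_k$ is filtered by sums of the bundles
\[
\mathcal G=\Lambda^{\nu}\otimes\overline M_{\delta}^{\otimes a'}\otimes\overline M_d^{\otimes g}(b')
\]
on $Y$, where $0\leq a'\leq a$, $\nu=2a-a'+v$ and $b'=b+(k-g)d-v$. Put $\kappa=a'+g$. From $g+v\leq k-1$ we get
\begin{equation}\label{eq:count}
\kappa\leq p-1,\qquad b'\geq b+d,\qquad\nu+\kappa\leq2p-k-1.
\end{equation}

\underline{\textit{Step 4. Vanishing of $T^{i-1}(\mathcal G)$.}} On the fibres of $Y\to\check\P$, the bundle $\overline M_{\delta}^{\otimes a'}\otimes\overline M_d^{\otimes g}$ is weakly $(e+d-2)$-regular. For $d\geq e$ this holds because it is weakly $(2e-2)$-regular, by \eqref{eq:ind} and Lemma \ref{lem:weak}.$(3)$. Otherwise $(d,e)=(2,3)$ and $\kappa\leq4$, and it follows from Lemma \ref{lem:weak}.$(2)$ and $(3)$.

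Since $i-1+b'\geq e+d-2$, we get $R^c\pi_*\mathcal G=0$ for $c\geq\max\{2,i-1\}$. This finishes the proof for $i\geq3$.

Let $i=2$, so that $b'\geq d+e-3\geq 1$. We need $H^r(\check\P,R^1\pi_*\mathcal G\otimes\omega_{\check\P})=0$. The bundle $R^1\pi_*\mathcal G$ is a sum of bundles $S_{\mu}Q\otimes\Lambda^{\nu}$. Here $(\mu,\dd,b')$ is an occurrence, and $\dd$ has $a'$ entries $\delta$ and $g$ entries $\delta+1$. By Serre duality and \eqref{eq:BW}, it suffices to show that $\mu_1+\kappa>\nu+\kappa$. As $\kappa\leq3\delta+1$, we can compare \eqref{eq:count} with Proposition \ref{prop:row} below.
\begin{itemize}
\item If $e=2$, then $k\geq3$ and $b'\geq\delta$. So $\nu+\kappa\leq4\delta<\mu_1+\kappa$.
\item If $e=3$ and $k\geq5$, then $b'\geq\delta+1$. So $\nu+\kappa\leq6\delta-2<\mu_1+\kappa$.
\item If $e=3$ and $k=4$, then $v=0$. Either $g=3$ and $b'=\delta+1$, or $b'>\delta+1$. So $\nu+\kappa\leq6\delta-1<\mu_1+\kappa$.
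\end{itemize}
This completes the induction. \qed

\begin{proposition}\label{prop:row}
Let $\delta\geq1$ and assume Theorem \ref{thm:tensor} for $d=\delta$. Let $(\mu,\dd,b)$ be an occurrence in which $\dd$ has $k\leq3\delta+1$ entries, each equal to $\delta$ or $\delta+1$.\\
$(1)$ If $b\geq\delta$, then $\mu_1+k\geq4\delta+1$.\\
$(2)$ If $b\geq\delta+1$, then $\mu_1+k\geq6\delta-1$. The inequality is strict if $b>\delta+1$, or if at least three entries of $\dd$ equal $\delta+1$.
\end{proposition}

\begin{proof}
\underline{\textit{Step 1.}} Suppose only that $b\geq1$, and let $\mu$ have $s+1$ rows. We claim that there is an occurrence $(\mu',\dd',b')$ with $\mu_1'\leq\mu_1-1$, of one of the following two kinds.
\begin{itemize}
\item[(I)] $b'=b-1$, and $\dd'$ arises from $\dd$ by deleting $s$ entries.
\item[(II)] $b'=b$, and $\dd'$ arises from $\dd$ by deleting $s+1$ entries.
\end{itemize}

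Take $\dim V=s+1$. The tensor product of the sequences \eqref{eq:restrict} is a resolution $C_{\bullet}$ of $\overline M_{\dd}(b)$ on $Y$. The term $C_a$ is a sum of bundles $\Lambda^a\otimes U\otimes M_{\dd'}(b)|_Y$, where $\dd'$ arises by deleting $a$ entries and $U$ is a polynomial representation of $GL(V)$.

The representation $S_{\mu}V$ occurs in $H^1(Y,C_0)=H^1(\P,M_{\dd}(b))$. It does not occur in $H^1(Y,\overline M_{\dd}(b))=H^0(\check\P,R^1\pi_*\overline M_{\dd}(b))$, because $Q$ has rank $s$. Hence it occurs in $H^a(Y,C_a)$ for some $a\geq1$.

Now $Y\to\P$ is the bundle of lines in $M_1$, which has rank $s$. So the direct images of $\Lambda^a$ vanish for $1\leq a<s$. For $a=s+v$ with $v\geq0$ only the $(s-1)$-th direct image is nonzero, and it equals $S^vM_1\otimes\det M_1=S^vM_1\otimes\det V\otimes\O(-1)$. Thus $S_{\mu}V$ occurs in
\[
\det V\otimes U\otimes H^{v+1}(\P,M_{\dd'}\otimes S^vM_1(b-1)),
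\]
where $\dd'$ has $k-s-v$ entries.

If $v\geq1$, then $\dd'$ has at most $3\delta-1$ entries, so $M_{\dd'}$ is weakly $2$-regular by Lemma \ref{lem:weak}.$(3)$. The sequence
\[
0\to S^vM_1\to S^vV\otimes\O\to S^{v-1}V\otimes\O(1)\to0
\]
then shows that the last cohomology group is zero for $v\geq2$, and is a quotient of $H^1(M_{\dd'}(b))$ for $v=1$. So $S_{\mu}V\subset\det V\otimes U\otimes S_{\mu'}V$ for an occurrence of kind (I) when $v=0$, or of kind (II) when $v=1$. The Littlewood--Richardson rule gives $\mu_1\geq\mu_1'+1$, which proves the claim.\\

\underline{\textit{Step 2.}} We repeat Step 1 until the twist is $0$. Each move lowers $\mu_1+k$ by at least $2$. We may therefore assume that $b=\delta$ in $(1)$, that $b=\delta+1$ in $(2)$, and that the first move is of kind (I).

For $1\leq j\leq b$ let $(\mu^j,\dd^j,j)$ be the last occurrence with twist $j$ in the chain, so that $\mu^b=\mu$. Let $\mu^j$ have $s_j+1$ rows and let $\dd^j$ have $k_j$ entries. Write $\mu_1=\delta+b+w$. Applying \eqref{eq:basic} at the end of the chain, we obtain
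\[
w\geq0,\qquad\mu_1^j\leq\delta+j+w,\qquad k_j\geq2+s_1+\cdots+s_j.
\]
Let $x_h$ be the number of indices $j$ with $s_j\leq h$. We claim that
\begin{equation}
h(\delta-1)x_h\leq(h+1)w+\delta(h-1+x_1+\cdots+x_{h-1}).\tag{$*_h$}
\end{equation}
This is clear if $x_h=0$. Otherwise let $j$ be the largest index with $s_j\leq h$. Then $k_j\geq2+(h+1)j-x_1-\cdots-x_h$, and
\begin{equation}\label{eq:average}
(h+1)(\delta+j+w)\geq|\mu^j|\geq k_j\delta+j.
\end{equation}
Together with $j\geq x_h$, these inequalities give $(*_h)$.

Put $u=w-x_1$, so that $(*_1)$ reads $(\delta-3)x_1\leq2u$. For $b=\delta$ we have $k\geq2+2b-x_1$, and hence $\mu_1+k\geq4\delta+2+u$. From $(*_1)$ and $x_1\leq\delta$ we get $u\geq-1$. This proves $(1)$.\\

\underline{\textit{Step 3.}} Let $b=\delta+1$. Since $k\geq2+4b-x_1-x_2-x_3$, we have
\[
\mu_1+k\geq6\delta+7-\Sigma,\qquad\text{where }\Sigma=x_1+x_2+x_3-w.
\]
So we may assume that $\Sigma\geq8$. As every $x_h$ is at most $\delta+1$, this gives
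\[
u\leq x_2+\delta-7\leq2\delta-6.
\]
For $\delta\leq2$ this contradicts $(*_1)$. For $\delta\geq3$ we get $x_1\leq4$, from $(*_1)$ if $\delta\geq4$ and from $x_1\leq b$ if $\delta=3$. Hence $z=w/(\delta-1)$ is at most $2$.

Suppose that $\delta\geq6$, so that $\delta/(\delta-1)\leq1.2$. Then $(*_1)$, $(*_2)$ and $(*_3)$ give in turn
\[
x_1\leq2z,\qquad x_2\leq2.7z+0.6,\qquad x_3\leq3.3z+1.1.
\]
As $w\geq5z$, we get $\Sigma\leq3z+1.7<8$, a contradiction.

So $\delta\in\{3,4,5\}$, and we claim that $u=2\delta-6$. For $\delta=3$ this follows from $(*_1)$. For $\delta=4,5$, the inequality $(*_2)$ gives
\[
2(\delta-1)(u+7-\delta)\leq2(\delta-1)x_2\leq3u+(\delta+3)x_1+\delta.
\]
By $(*_1)$ this yields $11u\geq14$ for $\delta=4$ and $3u\geq11$ for $\delta=5$, which proves the claim. It follows that $x_2=b$ and $\Sigma=8$. Hence $\mu_1+k\geq6\delta-1$.\\

\underline{\textit{Step 4.}} Suppose that equality holds and that three entries of $\dd$ equal $\delta+1$. Then $\mu_1=4\delta-5+x_1$ and $k=2\delta+4-x_1=2+\sum s_j$. In particular every move is of kind (I). Since $x_2=b$, the partition $\mu$ has at most three rows. So $3\mu_1\geq k\delta+b+3$, that is,
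\[
(\delta+3)x_1\geq2\delta^2-7\delta+19.
\]
As $x_1\leq4$, the pair $(\delta,x_1)$ is $(3,3)$, $(3,4)$ or $(4,4)$. In each case $(*_1)$ is an equality, and at most one $s_j$ equals $2$. Hence the list $\dd^j$ used in the proof of $(*_1)$ arises from $\dd$ by deleting at most two entries, and it still contains an entry $\delta+1$. Then \eqref{eq:average} is strict for $h=1$, and so is $(*_1)$. This is a contradiction.
\end{proof}

\noindent {\bf Proof of Theorem \ref{thm:main}.} Let $p$ be the index in the statement. In all three cases $p\leq3\ell-3$. We apply Lemma \ref{lem:criterion} with $U=S^{\ell}V$, so that $M_U=M_{\ell}|_X$. Let $0\leq k\leq p$ and $j\geq1$. The map \eqref{eq:koszul} is surjective if the two groups
\[
\textstyle H^1(\P,\bigwedge^{k+1}M_{\ell}(j\ell))\quad\text{and}\quad H^1(\P,\bigwedge^kM_{\ell}\otimes\mathcal I_X((j+1)\ell))
\]
vanish. We use the sequences
\[
\textstyle0\to\bigwedge^{a+1}M_{\ell}\to\bigwedge^{a+1}U\otimes\O_{\P}\to\bigwedge^aM_{\ell}(\ell)\to0.
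\]
The first group embeds in $H^2(\bigwedge^{k+2}M_{\ell}((j-1)\ell))$. This is zero by Theorem \ref{thm:tensor}.$(2)$, since $k+2\leq3\ell-1$.

In case $(1)$ the second group vanishes because $\bigwedge^kM_{\ell}\otimes\mathcal I_X$ is $(k+m)$-regular and $k+m\leq2\ell+1$. In cases $(2)$ and $(3)$ we have $H^1(\mathcal I_X(j\ell))=0$, so the second group embeds in $H^2(\bigwedge^{k+1}M_{\ell}\otimes\mathcal I_X(j\ell))$. By Theorem \ref{thm:tensor}, $\bigwedge^{k+1}M_{\ell}$ is weakly $1$-regular in case $(2)$ and weakly $2$-regular in case $(3)$. In both cases $\bigwedge^{k+1}M_{\ell}\otimes\mathcal I_X$ is weakly $(\ell+2)$-regular by Lemma \ref{lem:weak}.$(1)$, which gives the vanishing.

Optimality is proved in \S4.4. \qed

\section{Applications and examples}

\subsection{Twists of a regular line bundle}
Let $P$ be a $0$-regular line bundle on $X$. Put $W=H^0(X,P)$ and let $M_P$ be the kernel of $W\otimes\O_X\to P$. For $u\geq0$ define a sheaf $\mathcal K_u$ on $\P$ by
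\begin{equation}\label{eq:Ku}
\textstyle0\to\mathcal K_u\to\bigwedge^{u+1}W\otimes\O_{\P}\to\bigwedge^uM_P\otimes P\to0,
\end{equation}
and put $\mathcal K_{-1}=\O_{\P}$. The sheaf $\mathcal K_0$ is $1$-regular.

\begin{proposition}\label{prop:transfer}
Let $t\geq1$, and consider the following conditions.
\begin{enumerate}
\item[$(\alpha)$] $\bigwedge^uM_P\otimes P^j$ is $u$-regular for all $u\geq0$ and $j\geq1$.
\item[$(\beta)$] $\bigwedge^2W\otimes S^{2t-1}V\to H^0(M_P\otimes P(2t-1))$ is surjective.
\end{enumerate}
If $(\alpha)$ holds, then $A=P(t)$ satisfies $N_p$ for $p=\min\{2t,3t-3\}$. If $(\beta)$ holds as well, then $A$ satisfies $N_{3t-3}$.
\end{proposition}

\begin{proof}
Take $U=S^tV\otimes W$ in Lemma \ref{lem:criterion}. We must show that $H^1(\bigwedge^kM_U\otimes A^j)=0$ for $j\geq1$ and $k\leq3t-2$. If $(\beta)$ is not assumed, we may also suppose that $k\leq2t+1$.

There are exact sequences
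\begin{align*}
&0\to M_t\otimes W\to U\otimes\O_{\P}\to W\otimes\O_{\P}(t)\to0&&\text{on }\P,\\
&0\to M_t|_X\otimes W\to M_U\to M_P(t)\to0&&\text{on }X.
\end{align*}
Put $\mathcal E_a=\bigwedge^a(M_t\otimes W)$. It is a direct summand of a sum of copies of $M_t^{\otimes a}$. So it is $a$-regular, and by Theorem \ref{thm:tensor} it is weakly $2$-regular for $a\leq k+1$.\\

\underline{\textit{Case 1.}} Let $j\geq2$. Since $H^1(A^{j-1})=0$, the group embeds in $H^2(\bigwedge^{k+1}M_U\otimes A^{j-1})$. The latter sheaf is filtered by the sheaves
\[
\textstyle\mathcal E_{k+1-u}\otimes\bigwedge^uM_P\otimes P^{j-1}((u+j-1)t).
\]
They are weakly $2$-regular by $(\alpha)$ and Lemma \ref{lem:weak}.$(1)$, so they have no $H^2$.\\

\underline{\textit{Case 2.}} Let $j=1$. Let $\mathcal K$ be the kernel of the Koszul surjection $\bigwedge^{k+1}U\otimes\O_{\P}\to\bigwedge^kM_U\otimes A$. It suffices to show that $H^2(\P,\mathcal K)=0$. The surjection respects the filtrations defined by $M_t\otimes W$, and on the graded pieces it is induced by the surjections in \eqref{eq:Ku}. So $\mathcal K$ is filtered by the sheaves
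\[
\mathcal E_{k-u}\otimes\mathcal K_u((u+1)t),\qquad-1\leq u\leq k.
\]

The sheaf $\mathcal K_u((u+1)t)$ is $0$-regular for $u=-1$ and $u=0$. If $(\beta)$ holds, this is also true for $u=1$: condition $(\beta)$ says that $H^1(\mathcal K_1(2t-1))=0$, and $(\alpha)$ gives the higher vanishings. These pieces have no $H^2$ by Lemma \ref{lem:weak}.$(1)$.

For the remaining values of $u$ we have $k\leq(u+1)t+1$. By $(\alpha)$, the sheaves $\mathcal E_{k-u}\otimes\bigwedge^uM_P\otimes P$ and $\mathcal E_{k-u}$ are $k$-regular. After twisting by $(u+1)t$, the first has no $H^1$ and the second has no $H^2$. By \eqref{eq:Ku}, these pieces have no $H^2$ either.
\end{proof}

Condition $(\beta)$ is a form of determinantal presentation; compare \cite{SS}. To check it we put $j=2t-1$ and use the surjection
\[
\phi:W\otimes S^jV\otimes W\to W\otimes H^0(P(j)),\qquad w\otimes h\otimes w'\mapsto w\otimes hw'.
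\]
Let $y\mapsto\bar y$ interchange the two copies of $W$. Then $(\beta)$ says that every element of $H^0(M_P\otimes P(j))$ has the form $\phi(y)$ with $\bar y=-y$.

\subsection{Powers below the regularity}
Here $X$ may be singular.\\

\noindent {\bf Proof of Theorem \ref{thm:below}.$(1)$.} We apply Proposition \ref{prop:transfer} to $P=L^{\rho}$ and $t=\ell-\rho$.

Let $V_{\rho}\subset W$ be the image of $S^{\rho}V$. Then $M_P$ is an extension of a trivial bundle by $M_{V_{\rho}}$, and $M_{V_{\rho}}$ is a direct summand of $M_{\rho}|_X$. So tensoring a sheaf on $X$ with $M_P$ raises its regularity by at most one. This gives $(\alpha)$.

For $(\beta)$ we use the sequence $0\to W\otimes\mathcal I_X\to\mathcal K_0\to M_P\to0$ and the maps
\[
H^0(\mathcal K_0(j))\otimes S^{\rho}V\to H^0(\mathcal K_0(j+\rho))\to H^0(M_P\otimes P(j)).
\]
The first is surjective because $\mathcal K_0$ is $1$-regular. The second is surjective because $j+\rho=2\ell-\rho-1\geq m-1$. So every $z\in H^0(M_P\otimes P(j))$ equals $\phi(y)$ for some $y\in H^0(\mathcal K_0(j))\otimes W$. For such $y$ we have $\phi(\bar y)=0$, and hence $z=\phi(y-\bar y)$. \qed

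\subsection{Adjoint bundles}
Let $X\subset\P$ be smooth of dimension $n$ and codimension $c$, with normal bundle $\mathcal N$. Put $G=\mathcal N(-1)$, and let $J$ be the bundle of $1$-jets of $L$. There are exact sequences
\begin{equation}\label{eq:jets}
0\to G^*\to V\otimes\O_X\to J\to0,\qquad0\to\Omega_X^1(1)\to J\to\O_X(1)\to0.
\end{equation}
Thus $G$ is globally generated and $\det G=\det J=D$. In particular $D$ is nef. We use the following form of the Le Potier--Sommese theorem.

\begin{theorem}[{\cite[Proposition 1.7]{EL}}]\label{thm:LePotier}
Let $G$ be a globally generated bundle of rank $c$ and $H$ an ample line bundle on $X$. Then for $i>s_1+\cdots+s_k$,
\[
\textstyle H^i(X,K_X\otimes\bigwedge^{c-s_1}G\otimes\cdots\otimes\bigwedge^{c-s_k}G\otimes H)=0.
\]
\end{theorem}

\noindent {\bf Proof of Theorem \ref{thm:adjoint}.} For $n\leq3$ the bundle $A^2\otimes D^{1-n}=D^{3-n}\otimes B^2(2t)$ is nef, as asserted.

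Put $P=D\otimes B$. It is $0$-regular by Kodaira vanishing. Let $F_{\bullet}$ be a resolution of $P$ on $\P$ in which $F_0=W\otimes\O_{\P}$ and $F_s$ is a sum of copies of $\O_{\P}(-s)$. By Proposition \ref{prop:transfer}, it is enough to prove $(\alpha)$ in general and $(\beta)$ under the hypothesis of $(1)$.\\

\underline{\textit{Step 1.}} Condition $(\alpha)$ is due to Ein and Lazarsfeld, and we include the argument. Let
\[
\textstyle E=K_X\otimes M_P^{\otimes u}\otimes\bigwedge^{c-s_1}G\otimes\cdots\otimes\bigwedge^{c-s_k}G\otimes B',
\]
with $B'$ nef. We claim that $H^i(E(f))=0$ for $i>\sum s_l$ and $f\geq n+1+u-i$. The case $k=0$ gives $(\alpha)$.

For $u=0$ we may assume $i\leq n$, so $f\geq1$ and Theorem \ref{thm:LePotier} applies. To pass from $u$ to $u+1$, use the complex
\[
\cdots\to F_2|_X\to F_1|_X\to M_P\to0.
\]
It is exact at $M_P$. Its homology at $F_s|_X$ is $\bigwedge^s\mathcal N^*\otimes P=\bigwedge^{c-s}G\otimes B(-s)$. So $H^i(E\otimes M_P(f))=0$ provided that, for all $s\geq1$,
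\[
\textstyle H^{i+s-1}(E(f-s))=0\quad\text{and}\quad H^{i+s}(E\otimes\bigwedge^{c-s}G\otimes B(f-s))=0.
\]
For $f\geq n+2+u-i$ both are cases of the claim for $u$.\\

\underline{\textit{Step 2.}} We show that $(\beta)$ follows from
\begin{equation}\label{eq:even}
\textstyle H^s(X,\bigwedge^s\mathcal N^*\otimes A^2(-1))=0\quad\text{for all even }s\geq2.
\end{equation}
The homology of $F_{\bullet}\otimes F_{\bullet}$ in degree $s$ is $\bigwedge^s\mathcal N^*\otimes P^2$. The interchange of the two factors acts on it by $(-1)^s$. Indeed, compute locally with the Koszul complex on generators $e_1,\dots,e_c$. The homology is then the exterior algebra on the cycles $e_l\otimes1-1\otimes e_l$.

Let $C_{\bullet}$ be the invariant part of $F_{\bullet}\otimes F_{\bullet}$. It has no homology in odd degrees. Each $C_s$ is a sum of copies of $\O_{\P}(-s)$, with $C_0=S^2W\otimes\O_{\P}$ and $C_1=W\otimes F_1$. Put $j=2t-1$, so that $P^2(j)=A^2(-1)$. We have $H^s(C_{s+1}(j))=0$ for $s\geq1$. Together with \eqref{eq:even}, this shows that the kernel of $C_1(j)\to C_0(j)$ has no $H^1$. Hence
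\[
W\otimes H^0(F_1(j))\to S^2W\otimes S^jV\to H^0(P^2(j))
\]
is exact.

Now let $z=\phi(y)$ lie in $H^0(M_P\otimes P(j))$. The symmetric part of $y$ maps to zero in $H^0(P^2(j))$. So it equals the symmetric part of some $y'\in\ker\phi$. Then $y-y'$ is antisymmetric and $\phi(y-y')=z$, which is $(\beta)$.\\

\underline{\textit{Step 3.}} We prove \eqref{eq:even}. Fix $s$ with $2\leq s\leq n$, and for $x\geq0$ put
\[
H_x=A^2\otimes D^{-x-2}(n-1-s).
\]
The bundle $H_0=B^2(2t+n-1-s)$ is ample. If $1\leq x\leq n-1-s$, then $x+2\leq n-1$, so $H_x$ is ample by the hypothesis of $(1)$. We have
\[
\textstyle\bigwedge^s\mathcal N^*\otimes A^2(-1)=\bigwedge^{c-s}G\otimes K_X\otimes H_0(1).
\]

By the first sequence in \eqref{eq:jets} and its dual, any exterior power of $G$ has a left resolution whose $v$-th term is a sum of copies of $S^vJ^*$. Likewise any exterior power of $J$ has one whose $v$-th term is a sum of copies of $S^vG^*$. Apply this to $\bigwedge^{c-s}G$. The term with $v=0$ is handled by Kodaira vanishing. The terms with $v\geq1$ are handled by the case $x=0$ of the following claim.

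\emph{If $E$ is a tensor product of $w\geq0$ factors, each equal to $J^*$ or $G^*$, and $x\geq0$, then}
\[
H^{s+1+w+x}(X,J^*\otimes E\otimes K_X\otimes H_x(1))=0.
\]

We use descending induction on $x$. For $x>n-1-s$ the cohomological degree exceeds $n$. So we may assume that $x\leq n-1-s$, and then $H_x$ is ample.

If $w=0$, the bundle is an extension of $\Omega_X^{n-1}\otimes H_x$ by $K_X\otimes H_x$. The degree is at least $3$, so the group vanishes by the Kodaira--Akizuki--Nakano theorem.

If $w\geq1$, write one factor of $E$ as $\bigwedge^nJ\otimes D^{-1}$ or $\bigwedge^{c-1}G\otimes D^{-1}$, and resolve it as above. The $v$-th term of the resolution requires the claim for the pair $(w-1+v,\,x+1)$, which holds by induction. \qed\\

\noindent {\bf Proof of Theorem \ref{thm:below}.$(2)$.} Take $B=L^{\rho}\otimes D^{-1}$ and $t=\ell-\rho$ in Theorem \ref{thm:adjoint}. Then $A=L^{\ell}$, and $A^2\otimes D^{1-n}=B^{n-1}(2\ell-(n-1)\rho)$ is nef. \qed\\

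Taking $\rho=n+1$ gives a bound for all very ample line bundles on Fano, Calabi--Yau and abelian varieties.

\begin{corollary}
Let $X$ be smooth of dimension $n$, with $K_X^{-1}$ nef. Then $L^{\ell}$ satisfies $N_{3(\ell-n-2)}$ for all $\ell\geq\max\{n+2,\frac{n^2-1}{2}\}$.
\end{corollary}

\subsection{Plane curves}
It remains to see that Theorem \ref{thm:main} is optimal. Let $m\geq3$.\\

$(4.4.1)$ Let $\ell\geq m$. A smooth plane cubic is $m$-regular, and $L^{\ell}$ embeds it as an elliptic normal curve of degree $3\ell$. The minimal resolution of such a curve ends with $S(-3\ell)$ in homological degree $3\ell-2$. So $N_{3\ell-2}$ fails.\\

$(4.4.2)$ Let $\frac{m-1}{2}\leq\ell\leq m-1$, and let $X\subset\P^2$ be a smooth curve of degree $m$. It is $m$-regular, and $H^0(X,L^{\ell})=S^{\ell}V$. Put $c=1$ if $\ell\leq m-2$ and $c=2$ if $\ell=m-1$. Put $k=c(2\ell-m)+2$. Then $k\leq c\ell$, and $k$ exceeds the index in Theorem \ref{thm:main} by one.

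Since $H^1(\P^2,\bigwedge^kM_{\ell}(2\ell))=0$, the cokernel of \eqref{eq:koszul} for $U=S^{\ell}V$ and $j=1$ surjects onto $H^1(\P^2,\bigwedge^kM_{\ell}(2\ell-m))$. We show that this group is nonzero.

Let $\Gamma\cong\P^1$ be a smooth plane curve of degree $c$. The bundle $M_{\ell}|_{\Gamma}$ is the direct sum of $\O_{\P^1}(-1)^{\oplus c\ell}$ and a trivial bundle. So $\bigwedge^kM_{\ell}(2\ell-m)|_{\Gamma}$ has a summand $\O_{\P^1}(-2)$, and its $H^1$ is nonzero.

The bundle $\bigwedge^kM_{\ell}$ is weakly $(c-1)$-regular, by Lemma \ref{lem:weak}.$(2)$ for $c=1$ and by Theorem \ref{thm:tensor}.$(1)$ for $c=2$. Hence $H^2(\P^2,\bigwedge^kM_{\ell}(2\ell-m-c))=0$, and restriction to $\Gamma$ is surjective on $H^1$. Therefore $L^{\ell}$ fails $N_k$. This completes the proof of Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{BCR} W. Bruns, A. Conca and T. R\"omer, \emph{Koszul homology and syzygies of Veronese subalgebras}, Math. Ann. 351 (2011), 761--779.

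\bibitem{EL} L. Ein and R. Lazarsfeld, \emph{Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. 111 (1993), 51--67.

\bibitem{GP} F. J. Gallego and B. P. Purnaprajna, \emph{Projective normality and syzygies of algebraic surfaces}, J. Reine Angew. Math. 506 (1999), 145--180.

\bibitem{Green2} M. Green, \emph{Koszul cohomology and the geometry of projective varieties II}, J. Differential Geom. 20 (1984), 279--289.

\bibitem{L} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{OP} G. Ottaviani and R. Paoletti, \emph{Syzygies of Veronese embeddings}, Compositio Math. 125 (2001), 31--37.

\bibitem{Park} E. Park, \emph{Some effects of Veronese map on syzygies of projective varieties}, arXiv:math/0509710.

\bibitem{JPark} J. Park, \emph{Asymptotic vanishing of syzygies of algebraic varieties}, Comm. Amer. Math. Soc. 2 (2022), 133--148.

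\bibitem{SS} J. Sidman and G. G. Smith, \emph{Linear determinantal equations for all projective schemes}, Algebra Number Theory 5 (2011), 1041--1061.

\bibitem{Vu3} T. Vu, \emph{$N_6$ property for third Veronese embeddings}, arXiv:1303.5532.

\bibitem{Vu4} T. Vu, \emph{Fourth Veronese embeddings of projective spaces}, arXiv:2612.47758.

\end{thebibliography}

\end{document}
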